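# TRACY–WIDOM LIMIT FOR THE LARGEST EIGENVALUES OF NONLINEAR KERNEL MATRICES WITH GENERAL COVARIANCE

Claude

*Autonomous unpublished manuscript*

Let $X_1,\dots,X_n$ be independent $\mathcal N(0,\Sigma)$ vectors, and apply a function $f$ to their normalized inner products. We prove that the largest eigenvalues of the resulting centered kernel matrix have the Tracy–Widom fluctuations of the Gaussian orthogonal ensemble. The function may be any measurable function of polynomial growth other than a polynomial of degree at most two. It need not be continuous or odd. The covariance is general, subject to an edge condition, and the dimension may be of order $n$ or arbitrarily larger. The centering and scaling are explicit in the eigenvalues of $\Sigma$ and the Hermite coefficients of $f$.

The theorem applies to kernel principal component analysis, thresholded sample covariance matrices and dense random geometric graphs. For the last, it shows that the largest nontrivial eigenvalue stops detecting geometry at dimension $n^{7/3}$.

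**1. Introduction.** The largest eigenvalue of a white Wishart matrix has Tracy–Widom fluctuations [15]. This remains true after a few small spikes are added [2]. El Karoui [9] proved it for a large class of complex Wishart matrices with general covariance, gave formulas for the centering and scaling, and asked which features of the data produce this law. His theorem was extended to real and non-Gaussian data in [3, 16, 19]. Recent local laws [12, 21] allow the coordinates to be dependent, and Chen and Lyu [7] obtain the Tracy–Widom law under concentration of quadratic forms. In these results the entries of the matrix are inner products of independent vectors whose dimension is comparable to the size of the matrix.

Many procedures transform the inner products before computing eigenvalues. Kernel principal component analysis does so, as does entrywise thresholding of a sample covariance matrix. The adjacency matrix of a random geometric graph is a third example. The study of such matrices in high dimension began in [10], under a scaling for which the kernel linearizes. Cheng and Singer [8] introduced the scaling used here, under which the nonlinearity survives. They found the limiting spectral distribution; see also [20]. Fan and Montanari [13] found the limit of the norm for smooth odd kernels and isotropic data, and [17] treats extreme eigenvalues under polynomial scalings. These are first-order results. To our knowledge, the fluctuations at the edge have not been determined for any nonlinear kernel under this scaling. We determine them here.

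Let $X_1,\dots,X_n$ be i.i.d. $\mathcal N(0,\Sigma)$ in $\mathbb R^p$, and set
$$K_{ij}=n^{-1/2}f\bigl(X_i^\top X_j/\|\Sigma\|_F\bigr)\quad(i\ne j),\qquad K_{ii}=0.$$
Let $\mathbf e=n^{-1/2}(1,\dots,1)^\top$ and $P=I-\mathbf e\mathbf e^\top$. Kernel principal component analysis uses the centered matrix $PKP$, whose eigenvalues we call $l_1\ge l_2\ge\cdots$. Let $h_r$ be the orthonormal Hermite polynomials and $Z$ a standard normal variable. Put
$$a_r=\mathbf Ef(Z)h_r(Z),\qquad \nu=\sum_{r\ge2}a_r^2,\qquad T=\Sigma/\|\Sigma\|_F,\qquad \tau_j=a_1\sqrt n\,\lambda_j(T).$$

THEOREM 1. *Let $f$ be measurable with $|f(s)|\le C_0(1+|s|)^{C_0}$, and not almost everywhere equal to a polynomial of degree at most two. Let $p$ and $\Sigma\neq0$ depend on $n$, with $\operatorname{tr}\Sigma^2\ge n\|\Sigma\|^2/C_0$. Let $c$ be the unique positive solution, with $\max_j\tau_jc<1$, of*
$$\frac1n\sum_{j=1}^p\Bigl(\frac{\tau_jc}{1-\tau_jc}\Bigr)^2+\nu c^2=1.\tag{1}$$
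*Assume that $\limsup_n\max_j\tau_jc<1$. Define*
$$\mu=\frac1c+\nu c+\frac1n\sum_j\frac{\tau_j^2c}{1-\tau_jc}+\sqrt{2n}\,a_2^3(\operatorname{tr}T^3)^2c^2,\tag{2}$$
$$\sigma^3=\frac1{c^3}\Bigl(1+\frac1n\sum_j\Bigl(\frac{\tau_jc}{1-\tau_jc}\Bigr)^3\Bigr).\tag{3}$$
*Then*
$$\frac{n^{2/3}}{\sigma}\Bigl(l_1-\mu+\frac{a_0}{\sqrt n}\Bigr)\Longrightarrow\mathrm{TW}_1.$$
*For fixed $k$, the $k$ largest eigenvalues, normalized in the same way, have the joint limit law of the $k$ largest GOE eigenvalues. For all $\varepsilon,D>0$ and large $n$,*
$$\mathbf P\bigl(l_1>\mu-a_0n^{-1/2}+n^{-2/3+\varepsilon}\bigr)\le n^{-D}.$$
*If $f$ is odd, the same statements hold for the eigenvalues of $K$.*

For linear $f$, formulas (1)–(3) reduce to those of [9], with the diagonal removed. The last term of (2) is of order $n^{-1/2}$ when $p\asymp n$ and $a_2\neq0$. It does not appear in the limiting spectral distribution, but it is much larger than the fluctuations.

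COROLLARY 1 (Sufficient conditions). *The condition $\limsup\max_j\tau_jc<1$ holds in each of the following cases:*

1. *$a_1\le0$;*
2. *$n\|\Sigma\|^2/\operatorname{tr}\Sigma^2\to0$;*
3. *the largest eigenvalue of $\Sigma$ has multiplicity at least $\varepsilon n$, for a fixed $\varepsilon>0$;*
4. *$(\Sigma,n,p)$ belongs to the class $\mathcal G$ of [9], which includes the Toeplitz models treated there.*

For example, let $S$ be the sample covariance matrix of $p$ standard Gaussian observations of $n$ variables. Hard thresholding, soft thresholding or taking signs of the off-diagonal entries of $\sqrt p\,S$ gives $\sqrt nK$, with $\Sigma=I$ and $f$ odd. The theorem gives the null distribution of its largest eigenvalue.

COROLLARY 2 (Random geometric graphs). *Let $\Sigma=I$ and $p\ge\varepsilon n$. Join $i$ and $j$ when $X_i^\top X_j>t\sqrt p$, where $t$ is fixed. Theorem 1 applies to the adjacency matrix $\sqrt nK$. Put $\varsigma^2=a_0(1-a_0)$. If $n^{7/3}/p\to\kappa<\infty$, then*
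$$\frac{n^{2/3}}\varsigma\Bigl(l_1-2\varsigma+\frac{a_0}{\sqrt n}\Bigr)\Longrightarrow\mathrm{TW}_1+(a_1/\varsigma)^3\sqrt\kappa .$$
*If $n^{7/3}/p\to\infty$, the left side tends to $+\infty$ in probability.*

The normalization here is that of an Erdős–Rényi graph. For comparison, signed triangle counts detect geometry up to dimension $n^3$ in the spherical version of the model [4].

The proof replaces the observations, one at a time, by Gaussian vectors in the feature space of the kernel. We show that each replacement changes the relevant moments by $n^{-1+o(1)}$, even if $f$ is discontinuous. This yields both the a priori bounds and the limit law. No self-consistent equation for the kernel matrix is analyzed.

Several ideas are borrowed. Green function comparison at the edge comes from [11], replacement of whole rows from [23], and bootstrapping a priori bounds by comparison from [16]. The Gaussian calculus of Appendix B follows [5, 22]. The extrapolation that removes smoothness assumptions is in the spirit of the polynomial method of [6].

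**2. Framework.** We write $X\prec Y$, or $X=O_\prec(Y)$, if $\mathbf P(|X|>n^\varepsilon Y)\le n^{-D}$ for all $\varepsilon,D>0$ and large $n$, uniformly in any parameters. The variables that we integrate have all moments bounded by powers of $n$. Such bounds therefore pass to expectations and conditional expectations, up to errors $n^{-D}$. We use $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$, $\|\cdot\|_F$, $\|\cdot\|_4$ for the operator, Hilbert–Schmidt and Schatten 4-norms.

2.1. *The kernel operator.* Write $X_i=\Sigma^{1/2}x_i$ with $x_i$ standard Gaussian. The assumptions give $\|T\|_F=1$ and $\|T\|\le Cn^{-1/2}$. With $\bar f(x)=\mathbf E_yf(x^\top Ty)$, define
$$k(x,y)=f(x^\top Ty)-\bar f(x)-\bar f(y)+\mathbf E\bar f,\qquad A_{ij}=n^{-1/2}k(x_i,x_j)1_{i\ne j}.$$
If $f$ is odd, then $A=K$. Let $\mathcal K$ be the operator with kernel $k$ on $L^2$ of the standard Gaussian measure. Call its nonzero eigenvalues $\kappa_a$ and its orthonormal eigenfunctions $\phi_a$, and put $t_a=\sqrt n\kappa_a$. Set
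$$z_0(m)=\frac1m+\nu m+\frac1n\sum_j\frac{\tau_j^2m}{1-\tau_jm},\qquad\vartheta=\sqrt{2n}\,a_2^3(\operatorname{tr}T^3)^2=O(n^{-1/2}).$$
Then (1)–(3) read $z_0'(c)=0$, $\mu=z_0(c)+\vartheta c^2$ and $2\sigma^3=z_0''(c)$. We have $|\tau_j|\le C$, $n^{-1}\sum\tau_j^2=a_1^2$ and $\nu>0$. Also $c^3\sigma^3\ge\nu c^2$, because $\tau_jc/(1-\tau_jc)>-1$. Hence $c$, $\mu$ and $\sigma$ are bounded away from $0$ and $\infty$ for large $n$.

LEMMA 1. (i) *We have $\|\mathcal K\|_F\le C$, $|t_a|\le C$ and $t_a\le\max(0,\max_j\tau_j)+o(1)$.*

(ii) *There is a constant $C_1$ such that, with $\mathcal L=\{a:|\kappa_a|>C_1n^{-3/2}\}$, the number $b^2=\sum_{a\notin\m-\!\!\!\!\!\!\phantom{L}\mathcal L}\kappa_a^2$ is bounded away from $0$.*

(iii) *Uniformly for $m$ in a neighborhood of $c$ of fixed size,*
$$\frac1m+\frac1n\sum_a\frac{t_a^2m}{1-t_am}=z_0(m)+\vartheta m^2+O(1/n).$$

The proof is in Appendix A.1. Part (iii) explains (1)–(3). They are the formulas of [9], with the population covariance replaced by the operator $\sqrt n\,\mathcal K$.

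2.2. *Hybrid matrices.* Take an index set with at most $n$ elements, and declare each index either *true* or *Gaussian*. A true index $j$ carries the vector $x_j$. A Gaussian index carries an isonormal process $\gamma_j$ on $L^2$, and we write $\gamma_{ja}=\gamma_j(\phi_a)$. Let $\Omega$ be a GOE matrix with $\mathbf E\Omega_{ij}^2=1+\delta_{ij}$. All these objects are independent. Put
$$W_j(x)=k(x,x_j)\quad(j\text{ true}),\qquad W_j(x)=\gamma_j(k(x,\cdot))\quad(j\text{ Gaussian}).$$
The *hybrid* is the symmetric matrix $B$ with
$$\sqrt nB_{ij}=\begin{cases}W_j(x_i)1_{i\ne j},&i\text{ true},\\ \sum_{a\in\mathcal L}\kappa_a(\gamma_{ia}\gamma_{ja}-\delta_{ij})+b\,\Omega_{ij},&i,j\text{ Gaussian}.\end{cases}$$
Let $A_m$ be the $n\times n$ hybrid whose first $m$ indices are Gaussian. Thus $A_0=A$, and $A_n$ is orthogonally invariant.

Let $\mathsf C_{jk}=\langle W_j,W_k\rangle_{L^2}$. For true $j$, put $g_j(x)=x^\top Tx_j$ and $r_j=(\langle g_j,W_k\rangle)_k$. For Gaussian $j$, put $r_j=0$. For a vector $u$ and a positive semidefinite matrix $N$, define
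$$\|u\|_*=\max_j\bigl(|u_j|+|r_j^\top u|\bigr),\qquad [N]=\max_j\bigl(N_{jj}+r_j^\top Nr_j\bigr).$$

Now append one index to $B$. Let $(v,d)$ be the new off-diagonal column and diagonal entry if that index is true, so that $d=0$. Let $(\tilde v,\tilde d)$ be the same objects if it is Gaussian. Let $\mathcal F$ be generated by the variables defining $B$, and write $\mathbf E_{\mathcal F}$ for conditional expectation.

PROPOSITION 1. *We have $\|\mathsf C\|\prec1$ and $\tilde d\prec n^{-1/2}$. Moreover:*

(a) *For any $\mathcal F$-measurable matrix $N$, $v^\top Nv-n^{-1}\operatorname{tr}\mathsf CN\prec n^{-1}\|N\|_F$. The same holds for $\tilde v$.*

(b) *For fixed integers $m,q\ge0$,*
$$\sup_{\|u_1\|_*,\dots,\|u_m\|_*\le1}\Bigl|\mathbf E_{\mathcal F}\Bigl[d^{\,q}\prod_{l=1}^mu_l^\top v-\tilde d^{\,q}\prod_{l=1}^mu_l^\top\tilde v\Bigr]\Bigr|\prec\begin{cases}n^{-1},&m\text{ even},\\ n^{-1/2},&m\text{ odd}.\end{cases}$$

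PROPOSITION 2. *We have $(\lambda_1(A_n)-\mu)_+\prec n^{-2/3}$, and $\#\{j:\lambda_j(A_n)\ge\mu-s\}\prec1+ns^{3/2}$ for $s\ge0$. For fixed $k$, the vector $(n^{2/3}(\lambda_j(A_n)-\mu)/\sigma)_{j\le k}$ has the GOE edge limit.*

Proposition 1 is proved in Appendix B, and Proposition 2 in Appendix A.2.

**3. Proof of the main result.** Fix $0<\epsilon\le10^{-3}$ and put $\ell=n^{-2/3+\epsilon}$. Throughout this section, $z=E+i\eta$ with $E\ge\mu-\ell$ and $n^{-3/4}\le\eta\le1$. For a hybrid $B$, set
$$G=(B-z)^{-1},\qquad Y=\eta\operatorname{Im}\operatorname{tr}G=\sum_j\frac{\eta^2}{(\lambda_j-E)^2+\eta^2},\qquad\varrho=\eta+\frac{1+Y}{n\eta}.$$
By interlacing, deleting an index changes $Y$ by at most $2$. For $0\le\delta\le10^{-3}$, consider the hypothesis
$$Y(E+i\eta')\prec n^{1+\delta}\eta'\quad\text{for all }\eta'\in[\eta,1]\text{ and all }n\times n\text{ hybrids.}\tag{$H_\delta$}$$

3.1. *Resolvent bounds.*

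LEMMA 2. *Assume $(H_\delta)$, and let $B$ have size $n$ or $n-1$. With $\bar q=n^{-1}\operatorname{tr}\mathsf CG$,*
$$|z+\bar q|^{-1}+\max_j|G_{jj}|\prec n^\delta,\qquad[\operatorname{Im}G]\prec n^{4\delta}\varrho,\qquad[\,|G|\,]\prec n^{5\delta}.$$

PROOF. The spectral theorem gives
$$|G(z)|\preceq I+4\sum_{k\ge0:\,2^k\eta\le1}\operatorname{Im}G(E+i2^k\eta).\tag{4}$$
So $n^{-1}\operatorname{tr}|G|\prec n^\delta$, and the same holds after deleting an index. Let $G^{(j)}$ be the resolvent with $j$ deleted, extended by zeros. Let $v_j$ be the off-diagonal part of column $j$, and put $y_j=e_j-G^{(j)}v_j$. Schur's formulas are
$$1/G_{jj}=B_{jj}-z-v_j^\top G^{(j)}v_j,\qquad G=G^{(j)}+G_{jj}\,y_jy_j^\top,\qquad Ge_j=G_{jj}y_j.\tag{5}$$
Since $\eta|Ge_j|^2=\operatorname{Im}G_{jj}$, we have $\|G-G^{(j)}\|\le1/\eta$. This difference has rank one, so $\operatorname{tr}\mathsf C(G-G^{(j)})\prec1/\eta$. Also $\|G^{(j)}\|_F^2\le(Y+2)/\eta^2$ and $n\eta\ge n^{1/4}$. Proposition 1(a) now yields
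$$1/G_{jj}=-z-\bar q+O_\prec(n^{\delta/2-1/8})\quad\text{for every }j.\tag{6}$$
On the other hand, $\min_j|G_{jj}|\le n^{-1}\operatorname{tr}|G|\prec n^\delta$. With (6), this proves the first assertion.

Proposition 1(a) gives $\eta|y_j|^2=\eta+v_j^\top\operatorname{Im}G^{(j)}v_j\prec\varrho$. Hence $\operatorname{Im}G_{jj}\prec n^{2\delta}\varrho$.

Let $j$ be true, and let $\hat r$ be $r_j$ with its $j$th entry set to zero. That entry is $O_\prec(1)$. We have $\hat r=JTx_j$, where row $k\ne j$ of $J$ is $\mathbf E_x[W_k(x)x^\top]$. The matrix $J$ does not depend on $x_j$, and $\|J\|^2\le\|\mathsf C\|$ by Bessel's inequality. Thus, for $N\succeq0$ independent of $x_j$,
$$\hat r^\top N\hat r\prec n^{-1}\operatorname{tr}N.\tag{7}$$
Cauchy–Schwarz with the matrix $|G^{(j)}|$ gives $y_j^\top\hat r=-v_j^\top G^{(j)}\hat r\prec n^\delta$. By (5), $G\hat r=G^{(j)}\hat r+G_{jj}(y_j^\top\hat r)y_j$. Therefore
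$$\hat r^\top(\operatorname{Im}G)\hat r=\eta|G\hat r|^2\prec n^{4\delta}\varrho.$$
This proves the second assertion. The third follows from (4), since $\varrho\prec n^\delta$ at every scale in the sum and $|r_j|\prec1$. $\square$

3.2. *Replacing one observation.* Deleting index $m$ from $A_{m-1}$ or from $A_m$ gives the same hybrid $B$. Consider a linear statistic
$$S(B)=\operatorname{Im}\int\operatorname{tr}(B-z)^{-1}\,d\mathfrak m(z),$$
where $\mathfrak m$ is a deterministic complex measure carried by points at which $(H_\delta)$ holds. Put
$$\Delta=S(A_{m-1})-S(B),\qquad\tilde\Delta=S(A_m)-S(B),\qquad\rho_S=n^{65\delta}\int\frac\varrho\eta\,d|\mathfrak m|,$$
with $\varrho$ computed from $B$.

LEMMA 3. *We have $\Delta,\tilde\Delta\prec\rho_S$. For any fixed number $k$ of such statistics,*
$$\mathbf E_{\mathcal F}\bigl[\Delta_1\cdots\Delta_k-\tilde\Delta_1\cdots\tilde\Delta_k\bigr]\prec n^{-1}\rho_{S_1}\cdots\rho_{S_k}.$$

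PROOF. We first pass from linear to quadratic forms. For $N\succeq0$ and an auxiliary standard Gaussian vector $\zeta$, put $u=N^{1/2}\zeta$. Then $v^\top Nv=\mathbf E_\zeta(u^\top v)^2$ and $\mathbf E_\zeta\|u\|_*^2\le C[N]\log n$. We use an independent $\zeta$ for each quadratic form. Proposition 1(b) then shows that the conditional expectation of
$$d^{\,q}\prod_lv^\top N_lv$$
changes by $O_\prec(n^{-1}\prod_l[N_l])$ when $(v,d)$ is replaced by $(\tilde v,\tilde d)$. If $N_l$ is a complex function of $B$, the same holds with $[\,|N_l|\,]$, by splitting it into four positive parts.

Appending the index increases the trace of the resolvent by
$$\frac{1+v^\top G^2v}{g^{-1}-\xi},\qquad g=-\frac1{z+\bar q},\qquad\xi=v^\top Gv-\bar q-d.$$
The numerator is $O_\prec(\varrho/\eta)$. As in (6), $g\prec n^\delta$ and $g\xi\prec n^{-1/10}$. Hence
$$\frac1{g^{-1}-\xi}=g\sum_{s=0}^{10}(g\xi)^s+O_\prec(n^{\delta-11/10}).\tag{8}$$
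These statements also hold for $(\tilde v,\tilde d)$, with the same $g$, and they prove the first claim.

For the second claim, insert (8) in each factor and expand. The remainders are within the stated bound. What is left is a polynomial in $d$, $v^\top Gv$, $v^\top G^2v$ and their conjugates, with $\mathcal F$-measurable coefficients. Lemma 2 gives
$$\bar q,\,g\prec n^\delta,\qquad[\,|G|\,]\prec n^{5\delta},\qquad[\,|G^2|\,]=[\operatorname{Im}G]/\eta\prec n^{4\delta}\varrho/\eta.$$
Each factor thus costs at most $n^{65\delta}\varrho/\eta$ in the comparison above. It remains to integrate over the spectral parameters. $\square$

We shall use repeatedly the following form of Gronwall's lemma. If nonnegative numbers satisfy $|y_{m-1}-y_m|\le Cn^{-1}(y_m+\beta)$ for $m\le n$, then $\max_my_m\le C'(y_n+\beta)$.

3.3. *A priori bounds at the edge.* We show that all hybrids satisfy
$$Y(z)\prec n(\ell+\eta)^{3/2}.\tag{9}$$
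For $A_n$, this follows from Proposition 2 by summing over dyadic distances from $E$.

Suppose that $(H_\delta)$ holds at $z$, and apply Lemma 3 to $S=Y$. Here $\rho_S=n^{65\delta}\varrho\le n^{-1/8}Y(B)+3n^{65\delta}$. For an integer $R\ge1$, expand $(Y(B)+\Delta)^R$ and use Young's inequality. For every $\varepsilon>0$,
$$\bigl|\mathbf EY(A_{m-1})^R-\mathbf EY(A_m)^R\bigr|\le\frac Cn\Bigl(\mathbf EY(A_m)^R+n^{(65\delta+\varepsilon)R}\Bigr).$$
Gronwall's lemma and Markov's inequality give, for all hybrids,
$$Y(z)\prec n(\ell+\eta)^{3/2}+n^{65\delta}\prec n\eta.\tag{10}$$

Now $(H_0)$ is trivial at $\eta=1$. Since $Y$ increases with $\eta$, $(H_0)$ at height $\eta$ implies $(H_\delta)$ down to height $\eta n^{-\delta}$. Then (10) gives $(H_0)$ down to that height. With $\delta=10^{-3}$, finitely many steps reach $\eta=n^{-3/4}$. We may now take $\delta=0$ in Lemmas 2 and 3 and in (10). This proves (9).

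Next we exclude outliers. Let $E\ge\mu+\ell$, $\eta=n^{-2/3}$, and
$$S(B)=\sum_j\Bigl(\frac{\eta^2}{(\lambda_j-E)^2+\eta^2}\Bigr)^{\lceil2/\epsilon\rceil}.$$
By Cauchy's formula, $S$ has the form used in Section 3.2. The measure $\mathfrak m$ lives on the circle $|z-E-i\eta|=\eta/2$ and has total variation $O(\eta)$. By (9), $\rho_S\prec n^{-1/4}$. By Proposition 2, $S(A_n)\prec n^{-1}$. Lemma 3 gives, for even $R$,
$$\bigl|\mathbf ES(A_{m-1})^R-\mathbf ES(A_m)^R\bigr|\le\frac Cn\bigl(\mathbf ES(A_m)^R+n^{-R/5}\bigr).$$
So $S(A_m)\prec n^{-1/5}$. An eigenvalue within $\eta$ of $E$ would contribute a positive constant to $S$. The crude bound $\|A_m\|\prec\sqrt n$ and a union bound over a grid of values of $E$ now give
$$\mathbf P\bigl(\lambda_1(A_m)>\mu+\ell\bigr)\le n^{-D}\quad\text{for every }D\text{ and large }n.\tag{11}$$

3.4. *The limiting distribution.* Put $\eta=n^{-2/3-10\epsilon}$ and $\ell'=n^{-2/3-5\epsilon}$. For $|E-\mu|\le\ell$, let
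$$S_E=\frac1\pi\int_E^{\mu+2\ell}\operatorname{Im}\operatorname{tr}G(x+i\eta)\,dx,\qquad\mathcal N(E)=\#\{j:\lambda_j>E\}.$$
Consider an eigenvalue $\lambda\le\mu+\ell$ with $|\lambda-E|\ge\ell'$. Its contribution to $S_E$ differs from $1_{\lambda>E}$ by at most
$$C\,\frac\eta{\ell'}\,\frac{\ell^2}{(\lambda-\mu)^2+\ell^2}.$$
By (9), these errors sum to $O_\prec(n^{-3\epsilon})$. With (11), we obtain for both $A$ and $A_n$, with probability tending to one,
$$\mathcal N(E+\ell')-n^{-\epsilon}\le S_E\le\mathcal N(E-\ell')+n^{-\epsilon}.\tag{12}$$

By (9), $\rho_{S_E}\prec n^{-1/3+23\epsilon}$. Let $\Phi$ be a smooth function on $\mathbb R^k$ with bounded derivatives. Expand $\Phi(S_{E_1},\dots,S_{E_k})$ to third order around its value at $B$. By Lemma 3, its expectations for $A_{m-1}$ and $A_m$ differ by at most $n^{-4/3+93\epsilon}$ for large $n$. The sum over $m$ tends to zero.

Take $E_j=\mu+\sigma s_jn^{-2/3}$ and $\Phi=\prod_j\varphi(S_{E_j}-j+1)$. Here $\varphi$ is smooth and nonincreasing, equal to $1$ below $1/3$ and to $0$ above $2/3$. The event $\lambda_j\le E_j$ is the event $\mathcal N(E_j)\le j-1$, and the GOE limit has continuous marginals. So (12) and Proposition 2 show that
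$$\bigl(n^{2/3}(\lambda_j(A)-\mu)/\sigma\bigr)_{j\le k}\quad\text{has the GOE edge limit.}\tag{13}$$
Together with (11), this proves the assertions about $K$ for odd $f$.

3.5. *Centering the kernel matrix.* We show that the leading eigenvectors of $A$ are nearly orthogonal to $\mathbf e$. Take $z=\mu+i\ell$. For a hybrid $B$, restrict $\mathbf e$ to its index set and put
$$\mathcal Z=\operatorname{Im}\mathbf e^\top G\mathbf e=\ell|G\mathbf e|^2,\qquad\psi=n^{-1/2}(1+|G\mathbf e|).$$

We claim that $\|G\mathbf e\|_*\prec\psi$. Proposition 1(a) gives $y_j^\top\mathbf e\prec n^{-1/2}(1+|G^{(j)}\mathbf e|)$. By (9), $|y_j|\prec(\varrho/\ell)^{1/2}\prec n^{1/6}$. The identity
$$G\mathbf e=G^{(j)}\mathbf e+G_{jj}(y_j^\top\mathbf e)y_j$$
then shows that $|G^{(j)}\mathbf e|\prec1+|G\mathbf e|$. Pair the same identity with $e_j$ and with $\hat r$. The claim follows from (7) and $y_j^\top\hat r\prec1$.

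Appending an index increases $\mathbf e^\top G\mathbf e$ by
$$\frac{(n^{-1/2}-v^\top G\mathbf e)^2}{g^{-1}-\xi}\prec\psi^2.$$
Expand this by (8) and apply Proposition 1(b) as in Lemma 3. The odd case of (b) is needed only for the cross term, which carries a factor $n^{-1/2}$. The two conditional expectations differ by $O_\prec(n^{-1}(\psi+\psi^2))$. Since $\psi^2\le2/n+2\mathcal Z/(n\ell)$ and $n\ell\ge n^{1/3}$, we get
$$|\mathbf E\mathcal Z(A_{m-1})-\mathbf E\mathcal Z(A_m)|\le Cn^{-1}\bigl(\mathbf E\mathcal Z(A_m)+n^{-1/4}\bigr).$$
Orthogonal invariance and (9) give $\mathbf E\mathcal Z(A_n)=\mathbf EY/(n\ell)\le n^{-1/4}$. Hence $\mathbf E\mathcal Z(A)\le Cn^{-1/4}$.

Let $u_1,\dots,u_k$ be the leading eigenvectors of $A$. By (13), their eigenvalues lie within $\ell$ of $\mu$ with probability tending to one. On that event,
$$\sum_{j\le k}(\mathbf e^\top u_j)^2\le2\ell\,\mathcal Z(A)=o_P(n^{-2/3}).$$
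The kernel $k$ has mean zero in each argument, so $\mathbf E(\mathbf e^\top A\mathbf e)^2=O(1/n)$. The min–max principle on $\operatorname{span}(Pu_1,\dots,Pu_j)$, together with interlacing, gives
$$\lambda_j(A)-o_P(n^{-2/3})\le\lambda_j(PAP)\le\max(\lambda_j(A),0),\qquad j\le k.$$
Finally, $\bar f(x_i)=a_0+O_\prec(n^{-1/2})$ by the estimates opening Appendix A.1, and
$$PKP=PAP-n^{-1/2}P\operatorname{diag}\bigl(2\bar f(x_i)-\mathbf E\bar f\bigr)P.$$
Thus $\|PKP-PAP+a_0n^{-1/2}P\|\prec n^{-1}$. Theorem 1 follows from (11) and (13). $\square$

**4. Consequences and concluding remarks.**

4.1. *Proof of Corollary 1.* In case 1, all $\tau_j\le0$. In case 2, $\max_j|\tau_j|\to0$, while $c\le\nu^{-1/2}$. In case 3 with $a_1>0$, equation (1) gives $\varepsilon(\tau_1c)^2\le(1-\tau_1c)^2$. In case 4 with $a_1>0$, dropping $\nu c^2$ from (1) increases the solution. The resulting equation is, after rescaling, the one that defines $\mathcal G$. $\square$

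4.2. *Proof of Corollary 2.* Case 3 applies. We have $a_1>0$ and $a_1^2+\nu=\varsigma^2$. With $\tau=a_1\sqrt{n/p}$,
$$z_0(m)=\frac1m+\varsigma^2m+\frac{a_1^2\tau m^2}{1-\tau m},\qquad\vartheta=O(\sqrt n/p)=o(\tau).$$
Since $1/c+\varsigma^2c\ge2\varsigma$, we get $\mu-2\varsigma\ge\tau/C$. This proves the divergence. If $\tau\to0$, then $\mu=2\varsigma+(1+o(1))a_1^2\tau/\varsigma^2$ and $\sigma\to\varsigma$. This gives the shifted limit. $\square$

4.3. *Scope.* Replacing $f$ by $-f$ gives the corresponding theorem for the smallest eigenvalues. The exclusion of low-degree polynomials is needed only for Lemma 1(ii), which supplies a GOE component in $A_n$. Linear kernels belong to the theory of [9, 16, 19], and quadratic kernels are not covered here. We have not treated non-Gaussian observations, dimensions $p\ll n$, or the transition at $\max_j\tau_jc\to1$.

## APPENDIX A: THE KERNEL OPERATOR AND THE GAUSSIAN MODEL

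**A.1. Proof of Lemma 1.** Let $\Pi_r$ be the projection on the $r$th Wiener chaos, and identify that chaos with the symmetric tensors of order $r$. Put $s=|Ty|$, $\hat y=Ty/s$ and $a_r(s)=\mathbf Ef(sZ)h_r(Z)$. The $r$th chaos component of $x\mapsto f(x^\top Ty)$ is $a_r(s)\hat y^{\otimes r}$. In particular, $\bar f(y)=a_0(s)$.

The functions $a_r(s)$ and $\mathbf Ef(sZ)^2$ are smooth for $s>0$ and have polynomial growth. We have $\mathbf Es^2=1$. For independent $y,y'$, both $s^2-1$ and $\hat y^\top\hat y'$ are $O(n^{-1/2})$ in every $L^q$. The event $|s-1|>1/4$ has exponentially small probability, so we may insert smooth cutoffs in $s$. A smooth function of $s$ therefore differs from its value at $1$ by $O(n^{-1/2})$ in $L^q$, and by $O(1/n)$ in mean.

The kernel $\sum_{r>D}a_r(s)a_r(s')(\hat y^\top\hat y')^r$ has $L^2$ norm $O(n^{-(D+1)/2})$. Its mean is $\|\Pi_{>D}\bar f\|^2$, and centering it in both variables gives the kernel of $\mathcal K\Pi_{>D}\mathcal K$. Thus
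$$\|\mathcal K\Pi_{>D}\mathcal K\|_F+\|\Pi_{>D}\bar f\|^2\le C_Dn^{-(D+1)/2}.\tag{A.1}$$
We also have $\operatorname{tr}\mathcal K^2=a_1^2+\nu+O(1/n)$ and $\operatorname{tr}\mathcal K\Pi_{>2}\mathcal K\to\sum_{r\ge3}a_r^2>0$.

Let $Q$ be the projection on the eigenfunctions indexed by $\mathcal L$. Its rank is at most $Cn^3/C_1^2$. By (A.1) and Cauchy–Schwarz,
$$b^2\ge\operatorname{tr}(I-Q)\mathcal K\Pi_{>2}\mathcal K\ge\sum_{r\ge3}a_r^2-C/C_1-o(1).$$
This proves (ii).

Write $L=\sqrt n\mathcal K=L_1+L_2+L_3+R$. Here $L_1=a_1\sqrt nT$ acts on the first chaos. The operator $L_2$ acts on the second chaos, with eigenvalues $a_2\sqrt{2n}\,\lambda_i(T)\lambda_j(T)$ for $i\le j$. Finally, $L_3=\Pi_{>2}L\Pi_{>2}$. Direct computation and (A.1) give
$$\|L_2\|=O(n^{-1/2}),\qquad\|L_2\|_4=O(1),\qquad\|L_3\|_4^4=O(1/n),\qquad\|L_3\|_F^2=O(n).$$
For $r=1,2$, the kernel of $\Pi_rR$ is the centered version of the tensor-valued function
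$$y\mapsto\sqrt n\,\bigl(a_r(s)s^{-r}-a_r\bigr)(Ty)^{\otimes r}.$$
The pairing of $(Ty)^{\otimes r}$ with a unit tensor is $O(n^{-1/2})$ in $L^4$. Since $R$ is symmetric and $\Pi_{>2}R\Pi_{>2}=0$, we obtain $\|R\|_F=O(1)$ and $\|R\|=O(n^{-1/2})$. Therefore $\|L-L_1\|=O(n^{-1/4})$, which proves (i).

For a function $\varphi$ of $s$ with a smooth cutoff, integration by parts gives $\mathbf E[\varphi\,yy^\top]=(\mathbf E\varphi)I+\mathbf E\nabla_y^2\varphi$, and $\|\nabla_y^2\varphi\|\le C\|T\|^2$. Applied to $\varphi=a_1(s)/s-a_1$, this shows that $\|\Pi_1R\Pi_1\|=O(1/n)$.

Let $\Psi(t)=t^3m^2/(1-tm)$. The left side of (iii) is $1/m+m\operatorname{tr}\mathcal K^2+n^{-1}\operatorname{tr}\Psi(L)$. Taylor's formula for traces gives
$$\operatorname{tr}\Psi(L)=\sum_{r=1}^3\bigl(\operatorname{tr}\Psi(L_r)+\operatorname{tr}\Psi'(L_r)R\bigr)+O(\|R\|_F^2).$$
Since $\Psi'(t)=O(t^2)$, we have $|\operatorname{tr}\Psi'(L_1)R|\le Cn\|\Pi_1R\Pi_1\|$, and $|\operatorname{tr}\Psi'(L_r)R|\le C\|L_r\|_4^2\|R\|_F$ for $r=2,3$. These terms are $O(1)$. So is $|\operatorname{tr}\Psi(L_3)|\le C\|L_3\|_F\|L_3\|_4^2$. Lastly,
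$$\operatorname{tr}\Psi(L_2)=m^2\operatorname{tr}L_2^3+O(1)=n\vartheta m^2+O(1).$$
Adding the contribution of $L_1$ gives (iii). $\square$

**A.2. Proof of Proposition 2.** We use the following result on the deformed GOE. It is a special case of the edge local law, rigidity and universality theorems of [1, Section 2]; see also [18].

*Let $V$ be deterministic and symmetric, with $\|V\|\le C$, and let $1/C\le b\le C$. Suppose that $w_*\ge\lambda_1(V)+1/C$ solves $b^2n^{-1}\operatorname{tr}(w_*-V)^{-2}=1$. Put*
$$E_*=w_*+b^2n^{-1}\operatorname{tr}(w_*-V)^{-1},\qquad\sigma_*^3=b^6n^{-1}\operatorname{tr}(w_*-V)^{-3}.$$
*Then $V+bn^{-1/2}\Omega$ satisfies the conclusions of Proposition 2 with $(E_*,\sigma_*)$ in place of $(\mu,\sigma)$, uniformly in $V$ and $b$.*

(The equation used in [1] keeps the extra diagonal variance of the GOE. This moves the edge by $O(1/n)$ and does not affect the statement.)

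We have $A_n=V+bn^{-1/2}\Omega$, where
$$V=\frac1n\sum_{a\in\mathcal L}t_a(\xi_a\xi_a^\top-I)$$
and the $\xi_a=(\gamma_{ja})_{j\le n}$ are independent standard Gaussian vectors. Put
$$z_V(m)=\frac1m+\frac1n\sum_{a\in\mathcal L}\frac{t_a^2m}{1-t_am}.$$
Outside $\mathcal L$ we have $|t_a|\le C_1/n$. So Lemma 1 gives, near $c$,
$$z_V(m)+b^2m=z_0(m)+\vartheta m^2+O(1/n).\tag{A.2}$$
Both sides have bounded derivatives of every order there, so their derivatives agree up to $o(1)$. In particular, $z_V'(c)=-b^2+o(1)$. The function $m^2z_V'(m)$ is increasing. Hence there is a constant $\epsilon_1>0$ such that, with $c_1=c+\epsilon_1$, we have $t_ac_1\le1-\epsilon_1$ for all $a$, and $z_V'\le-\epsilon_1$ on $(0,c_1]$.

*The norm of $V$.* Let $\Xi$ be the matrix with rows $\xi_a^\top$. Split $\zeta\in\mathbb R^{\mathcal L}$ into $\zeta_+$ and $\zeta_-$ according to the sign of $t_a$. Then
$$n\lambda_1(V)+\sum_{\mathcal L}t_a=\max_{|u|=1,\,\zeta_+}\ \min_{\zeta_-}\Bigl(2\zeta^\top\Xi u-\sum_{\mathcal L}\zeta_a^2/t_a\Bigr).$$
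With independent standard Gaussians $g_0,g,h$, compare the processes $\zeta^\top\Xi u+|\zeta|g_0$ and $\zeta^\top g+|\zeta|h^\top u$. Their covariances differ by $(|\zeta||\zeta'|-\zeta^\top\zeta')(1-u^\top u')$. This is nonnegative and vanishes when $u=u'$. Apply Gordon's min–max comparison [14] on large balls. It bounds the upper tail of the displayed quantity by twice the upper tail obtained with the second process. Since $2|\zeta||h|\le c_1|\zeta|^2+|h|^2/c_1$, the second max–min is at most
$$\frac{|h|^2}{c_1}+\sum_{\mathcal L}\frac{t_ag_a^2}{1-t_ac_1}.$$
As $\sum t_a^2\le Cn$, it follows that $\lambda_1(V)\le z_V(c_1)+O_\prec(n^{-1/2})$. The same argument for $-V$, with a small constant in place of $c_1$, gives $\|V\|\le C$ with probability $1-O(n^{-D})$.

*The Stieltjes transform of $V$.* Let $w\ge z_V(c_1)+\epsilon_1^2/2$ be bounded. This range contains a neighborhood of $z_V(c)$ of fixed size. Put
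$$G=(w+in^{-2}-V)^{-1},\qquad m=n^{-1}\operatorname{tr}G,\qquad\bar m=\mathbf Em,\qquad q_a=n^{-1}\xi_a^\top G\xi_a.$$
We have $\|G\|\prec1$. The gradient of $m$ with respect to $\Xi$ is $O_\prec(1/n)$, so the Gaussian Poincaré inequality in $L^q$ gives $m-\bar m\prec1/n$. Integration by parts gives
$$\mathbf E(q_a-m)=t_a\mathbf E[mq_a]+t_an^{-2}\mathbf E\,\xi_a^\top G^2\xi_a.$$
Hence $(1-t_a\bar m)\mathbf E(q_a-m)=t_a\bar m^2+O_\prec(|t_a|/n)$. Also,
$$(w+in^{-2})\bar m-1=n^{-1}\sum_{\mathcal L}t_a\mathbf E(q_a-m).$$
The real part of $\bar m$ is bounded below, and its imaginary part is $O(n^{-2})$. So $w=z_V(\operatorname{Re}\bar m)+O_\prec(1/n)$ as long as $\operatorname{Re}\bar m\le c_1$. This inequality holds when $w$ is a large constant. By continuity it persists throughout the range, since equality would contradict the estimate just obtained. Therefore
$$n^{-1}\operatorname{tr}(w-V)^{-1}=z_V^{-1}(w)+O_\prec(1/n).$$

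*Conclusion.* The point $w_*$ minimizes the convex function $w+b^2n^{-1}\operatorname{tr}(w-V)^{-1}$, and $E_*$ is the minimum. Near $z_V(c)$, this function has bounded derivatives of every order. It is within $O_\prec(1/n)$ of (A.2) evaluated at $m=z_V^{-1}(w)$. Since $z_0'(c)=0$, $z_0''(c)=2\sigma^3$ and $\vartheta^2=O(1/n)$, we obtain
$$w_*=z_V(c)+o(1),\qquad E_*=\mu+O_\prec(1/n),\qquad\sigma_*=\sigma+o(1),$$
with probability $1-O(n^{-D})$. In particular, $w_*-\lambda_1(V)$ is bounded below. The quoted result, applied conditionally on $V$, completes the proof. $\square$

## APPENDIX B: PROOF OF PROPOSITION 1

Let $x$ be the vector carried by the new true index, and put $w=\sqrt nv=(W_j(x))_j$. Given $\mathcal F$, this vector has mean zero and covariance $\mathsf C$. Let $w^G\sim\mathcal N(0,\mathsf C)$. We shall prove, for fixed $m$ and even $R$, that
$$\sup_{|u|=1}\mathbf E_{\mathcal F}(u^\top w)^2\prec1,\qquad\sup_{\|N\|_F=1}\mathbf E_{\mathcal F}(w^\top Nw-\operatorname{tr}\mathsf CN)^R\prec1,\tag{B.1}$$
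$$\sup_{\|u_l\|_*\le1}n^{-m/2}\Bigl|\mathbf E_{\mathcal F}\Bigl[\prod_{l\le m}u_l^\top w-\prod_{l\le m}u_l^\top w^G\Bigr]\Bigr|\prec\begin{cases}n^{-1},&m\text{ even},\\ n^{-1/2},&m\text{ odd}.\end{cases}\tag{B.2}$$
Here the vectors and matrices are real. The complex case follows by linearity.

**B.1. The Gaussian column.** We first deduce the proposition from these bounds. By (B.1), $\|\mathsf C\|\prec1$ and (a) holds for $v$.

Given $\mathcal F$, the vector $\sqrt n\tilde v$ is centered Gaussian. Call its covariance $\tilde{\mathsf C}$, and put $\mathcal K_s=(I-Q)\mathcal K$, so that $\|\mathcal K_s\|\le C_1n^{-3/2}$. The matrix $\mathsf C-\tilde{\mathsf C}$ has three kinds of blocks.

- The true–true block is zero.
- The true–Gaussian block has entries $\gamma_k(\mathcal K_sW_j)$. Given the true vectors, its columns are independent and Gaussian, with covariance of norm at most $\|\mathcal K_s\|^2\|\mathsf C\|$. Its norm is thus $O_\prec(1/n)$.
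- The Gaussian–Gaussian block has entries $\sum_{a\notin\mathcal L}\kappa_a^2(\gamma_{ja}\gamma_{ka}-\delta_{jk})$. Bernstein's inequality and a net bound its norm by $O_\prec(\sqrt{n\operatorname{tr}\mathcal K_s^4}+n\|\mathcal K_s\|^2)=O_\prec(1/n)$.

So $\|\mathsf C-\tilde{\mathsf C}\|\prec1/n$. The Hanson–Wright inequality gives (a) for $\tilde v$. Wick's formula and (B.2) give (b) for $q=0$.

The bound $\tilde d\prec n^{-1/2}$ follows from $\|\mathcal K\|_F\le C$. It gives (b) when $q\ge2$, and when $q=1$ with $m$ odd. For the remaining case, let $\Phi=\prod_lu_l^\top\tilde v$ and let $\gamma$ be the new isonormal process. Two integrations by parts give
$$\mathbf E_{\mathcal F}[\tilde d\,\Phi]=n^{-1/2}\sum_{a\in\mathcal L}\kappa_a\mathbf E_{\mathcal F}\,\partial_{\gamma_a}^2\Phi\prec n^{-1/2}\|\mathcal K\|\le C/n.$$
Here we used that each linear factor of $\Phi$ has gradient $O_\prec(1)$.

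**B.2. Removing the lack of smoothness.** The expressions inside the suprema in (B.1) and (B.2) are polynomials in mixed moments of the coordinates of $w$. The degrees of these polynomials and the orders of the moments are bounded. Their coefficients are bounded by a fixed power of $n$. For any $D_0$, we construct centered vectors $w^\theta$, $0\le\theta\le1$, with three properties.

(S1) The conditional moments of $w^1$ that occur agree with those of $w$ up to $O_\prec(n^{-D_0})$.

(S2) Each such moment of $w^\theta$ agrees with a polynomial in $\theta$ of bounded degree, up to $O_\prec(n^{-D_0})$, uniformly on $[0,1]$.

(S3) The bounds (B.1) and (B.2) hold for $w^\theta$, with its own covariance, uniformly for $\theta\le1/2$.

A polynomial $\mathcal Q$ of bounded degree satisfies $|\mathcal Q(1)|\le C\sup_{[0,1/2]}|\mathcal Q|$. So these properties, with $D_0$ large, imply (B.1) and (B.2).

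Fix a large integer $D$. Let $s=|Tx|$, and let $0\le\chi\le1$ be a smooth cutoff supported in $[1/2,2]$ and equal to $1$ on $[3/4,5/4]$. Define
$$\alpha_r(x)=\chi(s)a_r(s)s^{-r},\qquad\beta(x)=\chi(s)\sum_{r>D}a_r(s)^2,\qquad H_j(x)=\sum_{r=1}^D\alpha_r(x)\,\gamma_j\bigl((Tx)^{\otimes r}\bigr).$$
Let $\omega_j$ be new independent standard normal variables, and put $s_j=|Tx_j|$. Set
$$w_j^\theta=\begin{cases}f\bigl(\theta g_j(x)+\sqrt{1-\theta^2}\,s_j\omega_j\bigr)-\bar f(x_j)-\alpha_0(x)+\mathbf E\alpha_0,&j\text{ true},\\ \theta\bigl(H_j(x)-\mathbf E_xH_j+\sqrt{\beta(x)}\,\omega_j\bigr),&j\text{ Gaussian}.\end{cases}$$

*Proof of (S1).* The cutoffs cause exponentially small errors. Up to such errors, for Gaussian $j$ we have $W_j=H_j-\mathbf E_xH_j+W_j^>$, where $W_j^>(x)=\gamma_j(\Pi_{>D}k(x,\cdot))$. These Gaussian fields are independent of each other and of the $H_j$. Their covariance is the kernel of $\mathcal K\Pi_{>D}\mathcal K$.

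Regard a mixed moment $\mathbf E_x\prod_lW_{j_l}(x)$ as a polynomial in the fields $W_j^>$. Its variance is an integral over two independent points $x,x'$. By Wick's formula, every term of the integrand contains a covariance between $x$ and $x'$. By (A.1) and Cauchy–Schwarz, the variance is $O_\prec(n^{-D/2})$. Hypercontractivity shows that the moment is within $O_\prec(n^{-D/4})$ of its average over these fields.

That average is the moment obtained by replacing each $W_j^>(x)$ with an independent normal variable of the same variance. By (A.1), this variance is $\beta(x)+O(n^{-D/4})$ in $L^q(dx)$. This proves (S1) when $D$ is large.

The same variance bound gives $\langle g_j,W_k^>\rangle\prec n^{-D/4}$. Since $\alpha_0$ is even, we also have
$$\mathbf E_{\mathcal F}[g_jw_k^\theta]=\theta(r_j)_k+O_\prec(n^{-D/4}).\tag{B.3}$$

*Proof of (S2).* Integrate out the $\omega_j$ for Gaussian $j$. Replace $\alpha_r$ and $\beta$ by Taylor polynomials in $s^2-1$ of high fixed degree. Up to $O_\prec(n^{-D_0})$, each moment becomes a bounded sum of powers of $\theta$ times expressions
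$$I(\theta)=\mathbf E_{\mathcal F}\Bigl[S(x)\prod_l\varphi_l(\zeta_l^\theta)\Bigr].$$
Here $S$ is a polynomial of bounded degree with $L^2$ norm $O_\prec(1)$. The $\varphi_l$ are measurable, of polynomial growth and independent of $\theta$. The vector $\zeta=(g_j/s_j)_j$ ranges over a bounded number of distinct true indices, and $\zeta^\theta=\theta\zeta+\sqrt{1-\theta^2}\,\omega$.

The covariance of $\zeta$ is $I+\mathcal E$ with $\|\mathcal E\|\prec n^{-1/2}$. That of $\zeta^\theta$ is $I+\theta^2\mathcal E$. The conditional expectation of $S$ given $\zeta$ is a polynomial of bounded degree with coefficients $O_\prec(1)$. By Gaussian regression, its conditional expectation given $\zeta^\theta$ is a polynomial in $\zeta^\theta$, $\theta$ and the entries of $(I+\theta^2\mathcal E)^{-1}$.

Write $I(\theta)$ as an integral against the density of $\mathcal N(0,I+\theta^2\mathcal E)$. On the event $\|\mathcal E\|\le n^{-1/3}$, this integral extends holomorphically to $|\theta|\le n^{1/7}$. It is bounded there by a fixed power of $n$. By Cauchy's estimates, a Taylor polynomial of bounded degree approximates it on $[0,1]$ to within $n^{-D_0}$. This proves (S2).

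**B.3. Derivative bounds and concentration.** Fix $\theta\le1/2$. In the rest of the appendix, expectations are over $(x,\omega)$, and $O(\cdot)$ denotes a bound in any fixed $L^q$, up to a factor $n^\varepsilon$. Each bound holds on an $\mathcal F$-event whose complement has probability smaller than any fixed power of $1/n$. That event does not depend on $\theta$ or on the test vectors. We use the Poincaré inequality $\|F-\mathbf EF\|_q\le C_q\|\,|\nabla F|\,\|_q$.

Given $x$, the coordinates of $w^\theta$ are independent. Let $U^{(a)}(x)$ be the vector of their conditional cumulants of order $a$. We claim that there is $\Lambda(x)=O(1)$ such that $F=u^\top U^{(a)}$ satisfies, for all $u$ and $h$,
$$|\nabla F|\le\Lambda|u|,\qquad\|\nabla^2F\|\le\Lambda\|u\|_\infty,$$
$$\|\nabla^3F[h,\cdot,\cdot]\|\le\Lambda\|u\|_\infty\Bigl(\max_j|g_j(h)|+n^{-1/2}|h|\Bigr).\tag{B.4}$$
Three kinds of terms occur in $U_j^{(a)}$.

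The first is a function of $g_j$. Because $\theta\le1/2$, the noise makes it smooth, with derivatives of polynomial growth. The matrix with rows $(Tx_j)^\top$ has norm $O_\prec(\sqrt n\|T\|+\|T\|_F)=O_\prec(1)$. The chain rule gives (B.4).

The second is $\alpha_0$ or $\beta$. Their $r$th derivatives have norm at most $C\|T\|^r$. Since $\sum|u_j|\le\sqrt n|u|$, they contribute at most $C|u|n^{(1-r)/2}$ to $\|\nabla^rF\|$.

The third is $H_j$. For fixed $x$, the quantity $\sum_ju_j\nabla^rH_j(x)[h_1,\dots,h_r]$ is a Gaussian multilinear form in $u,Th_1,\dots,Th_r$. Its variance is at most $C|u|^2\prod_l|Th_l|^2$. By the Sudakov–Fernique inequality, its expected supremum over unit vectors $u,h_1,\dots,h_r$ is at most
$$C\bigl(\sqrt n\|T\|^r+\|T\|_F\|T\|^{r-1}\bigr)\le Cn^{(1-r)/2}.$$
Gaussian concentration gives the same order for all moments. Fubini's theorem and Markov's inequality transfer the bound to $L^q(dx)$. Since $|u|\le\sqrt n\|u\|_\infty$, the second and third kinds of terms also satisfy (B.4).

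Write $w^\theta=U+\zeta$, where $U=U^{(1)}$. Conditionally on $x$, the moment inequalities for linear and quadratic forms in independent centered variables give
$$u^\top\zeta=O(|u|),\qquad U^\top N\zeta=O(|NU|),\qquad\zeta^\top N\zeta-\sum_jN_{jj}U_j^{(2)}=O(\|N\|_F)$$
for symmetric $N$. Poincaré's inequality gives $u^\top U=O(|u|)$, and hence $|NU|=O(\|N\|_F)$. A second application shows that $U^\top NU$ and $\sum_jN_{jj}U_j^{(2)}$ are within $O(\|N\|_F)$ of their means. This proves (B.1) for $w^\theta$.

**B.4. Matching of moments.** Let $\|u_l\|_*\le1$, and put $F_l=n^{-1/2}u_l^\top U$. By (B.4),
$$\mathbf EF_l=0,\qquad|\nabla F_l|=O(1),\qquad\|\nabla^2F_l\|=O(n^{-1/2}).\tag{B.5}$$
The mean of $g_j(\nabla F_l)$ equals $\mathbf E[g_jF_l]$, which is $O(n^{-1/2})$ by (B.3). This is where the vectors $r_j$ are needed. Poincaré's inequality bounds its fluctuation by $O(n^{-1/2})$ as well. So (B.4) gives
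$$\|\nabla^3F_l(x')[\nabla F_{l'}(x''),\cdot,\cdot]\|=O(1/n)\tag{B.6}$$
whenever $x'$ and $x''$ are both standard Gaussian, whatever their joint law.

With $x'$ now an independent copy of $x$, define
$$\Gamma(F,F')(x)=\int_0^1\mathbf E_{x'}\bigl\langle\nabla F(tx+\sqrt{1-t^2}\,x'),\nabla F'(x)\bigr\rangle\,dt.$$
Then $\operatorname{Cov}(F,F')=\mathbf E\,\Gamma(F,F')$. Put $\Gamma_l=\Gamma(F_1,F_l)$ and $\Gamma_{ll'}=\Gamma(\Gamma_l,F_{l'})$. Differentiating and using (B.5) and (B.6) gives $|\nabla\Gamma_l|=O(n^{-1/2})$ and $\|\nabla^2\Gamma_l\|=O(1/n)$. Hence $\Gamma_{ll'}=O(n^{-1/2})$ and $|\nabla\Gamma_{ll'}|=O(1/n)$.

Let $\Phi=F_2\cdots F_m$, and let $\partial_l$ remove the factor $F_l$. Applying the covariance identity twice, and then Poincaré's inequality to $\Gamma_{ll'}$, gives
$$\mathbf E[F_1\Phi]=\sum_l\mathbf E[F_1F_l]\,\mathbf E\,\partial_l\Phi+\sum_{l\ne l'}\mathbf E\Gamma_{ll'}\,\mathbf E\,\partial_l\partial_{l'}\Phi+O(1/n).\tag{B.7}$$
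By induction, odd mixed moments of the $F_l$ are $O(n^{-1/2})$. For even $m$, the second sum therefore is $O(1/n)$. So even mixed moments obey Wick's formula up to $O(1/n)$. The bound on odd moments needs only one application of the identity, and it holds for any functions satisfying (B.5).

It remains to include the conditional noise. The moment–cumulant formula gives
$$\mathbf E\Bigl[\prod_{l\le m}n^{-1/2}u_l^\top w^\theta\Bigm|x\Bigr]=\sum_\pi\prod_{J\in\pi}q_J(x),\qquad q_J=n^{-|J|/2}\sum_jU_j^{(|J|)}\prod_{l\in J}(u_l)_j,$$
where $\pi$ runs over the partitions of $\{1,\dots,m\}$. By (B.4), the factors are as follows.

- If $J=\{l\}$, then $q_J=F_l$.
- If $|J|=2$, then $q_J=\mathbf Eq_J+n^{-1/2}F_J$, where $F_J$ satisfies (B.5) and $\mathbf Eq_J=O(1)$.
- If $|J|=3$, then $q_J=\mathbf Eq_J+O(1/n)$, with $\mathbf Eq_J=O(n^{-1/2})$.
- If $|J|\ge4$, then $q_J=O(1/n)$.

For odd $m$, every term has expectation $O(n^{-1/2})$. For even $m$, consider a term with exactly one correction of order $n^{-1/2}$, coming from a pair or a triple. That correction multiplies an odd number of functions satisfying (B.5), so the term has expectation $O(1/n)$. Terms with two or more corrections are also $O(1/n)$.

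The remaining terms contain only the $F_l$ and the constants $\mathbf Eq_{\{l,l'\}}$. By (B.7), they sum, up to $O(1/n)$, to Wick's formula for the covariance $\mathbf E[F_lF_{l'}]+\mathbf Eq_{\{l,l'\}}$. This is the covariance of the variables $n^{-1/2}u_l^\top w^\theta$. Thus (B.2) holds for $w^\theta$, which proves (S3) and Proposition 1. $\square$
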